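# Diffusive polymer flows in the plane with arbitrarily weak or zero viscosity

Claude

*Autonomous unpublished manuscript*

**Abstract.** La proved global well-posedness of the two-dimensional Navier–Stokes–Fokker–Planck system with centre-of-mass diffusion. For Hookean springs, we show that the viscous term can be replaced by $\nu(-\Delta)^\beta$ with any $\beta\in(0,1]$. We also show that global solutions with finite enstrophy exist when $\nu=0$. The data may be arbitrarily large, and the full stretching term is kept. For all of La's potentials, with the usual viscosity, we remove his entropy and higher-moment hypotheses.

## 1. Results

Let $U(m)=|m|^{2q}$ with $q\ge1$, and let $\epsilon>0$, $\nu\ge0$, $0<\beta\le1$. On $\mathbb R^2_x\times\mathbb R^2_m$ consider

$$\partial_tu+u\cdot\nabla u+\nabla P+\nu(-\Delta)^\beta u=\operatorname{div}\sigma,\quad \operatorname{div}u=0,\quad \sigma=\int m\otimes\nabla U\,\mu(dm),\tag{1.1}$$

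$$\partial_t\mu+u\cdot\nabla_x\mu+\operatorname{div}_m\big((\nabla u\,m-\epsilon\nabla U)\mu\big)=\Delta_x\mu+\epsilon\Delta_m\mu .\tag{1.2}$$

The centre-of-mass diffusivity and the coupling constant have been scaled to $1$. Put $M[\mu]=\int(1+U)\,\mu(dm)$. We always assume that $u_0$ is divergence free and that $\mu_0\ne0$ is a nonnegative measure with

$$M_0:=M[\mu_0]\in L^1\cap L^2(\mathbb R^2_x).$$

A *solution* on $[0,T]$ is a distributional solution such that $u\in L^4_tH^1$, $\mu\ge0$ is narrowly continuous, and $M[\mu]\in L^\infty_t(L^1\cap L^2)$.

Write $A=\nabla u=(\partial_ju_i)$, $L=\partial_t+u\cdot\nabla-\Delta$, $\rho=\int\mu(dm)$ and $\Sigma=(\sigma,\rho)$. For $q=1$ the moments satisfy the diffusive Oldroyd-B equations

$$L\sigma=A\sigma+\sigma A^T+k(\rho I-\sigma),\qquad L\rho=0,\qquad k=4\epsilon.\tag{1.3}$$

### Previous results

*Full viscosity ($\beta=1$, $\nu>0$).* Constantin and Kliegl [CK] proved global regularity for (1.1), (1.3). La [La] proved global well-posedness of (1.1)–(1.2) for all $q\ge1$. He assumes $u_0\in H^2$, finite entropy, $H^1$ regularity of the even moments up to order $8q-2$, and bounds on higher moments. Weak solutions and macroscopic closure for $q=1$ are treated in [BS, DS], and creeping flow in [WZZ]. These arguments use the bound $\nabla u\in L^2_{t,x}$ from the energy law, which is lost when $\beta<1$ or $\nu=0$.

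*No viscosity.* This case has mostly been studied with constant $\rho$. Elgindi and Rousset [ER] proved global regularity for large data when the bilinear term is deleted, and for small data when it is kept. The later results known to me that keep the stretching term also impose a smallness condition, even for weak solutions with $u\in H^1$. See [CWZZ], and [LL] with the references there.

### New results

**Theorem 1.** *Let $q=1$, $0<\beta\le1$, $0\le\nu\le\bar\nu$ and $u_0\in H^1$. There is a global solution with the following properties on every interval $[0,T]$.*

*(a) $u\in L^\infty_tH^1$ and $\Sigma\in L^\infty_t(L^1\cap L^2)\cap L^2_tH^1$, with bounds independent of $\nu\in[0,\bar\nu]$.*

*(b) If $u_0\in H^2$ and $\Sigma_0\in H^1$, then $\nabla u\in L^\infty_tL^r$ for all $2\le r<\infty$, with bounds independent of $\nu$.*

*(c) If in addition $\nu>0$, then $\nabla u\in L^1_tL^\infty$ and the solution is unique in the class (a). For each $n\geq3$, $H^n$ regularity of $(u,\Sigma)$ is propagated.*

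La's data satisfy the hypotheses of (b). For Hookean springs, his global existence and uniqueness theorem therefore extends from $\beta=1$ to every $\beta\in(0,1]$, and so does the theorem of [CK]. Existence extends to the Euler–Fokker–Planck system.

**Theorem 2.** *Let $q\ge1$, $\beta=1$, $\nu>0$ and $u_0\in H^{1/2}$. Then (1.1)–(1.2) has a unique global solution.*

Here $\mu_0$ may be singular in $m$, and no moment beyond the elastic energy is required.

I do not prove uniqueness or full smoothness for $\nu=0$, nor Theorem 1 for $q>1$.

### Idea of the proof

It is classical that stretching preserves $\det\sigma$. Consequently $D=2\sqrt{\det\sigma}$ solves a drift–diffusion equation with a nonnegative source $F$. Since $D\le\operatorname{tr}\sigma$, the integral $\iint F$ is finite. This scale-invariant bound replaces the viscous dissipation.

However, $D$ does not control $\sigma$ where $\sigma$ is nearly of rank one. We correct $\operatorname{div}\sigma$ by a nonlinear term so that its source vanishes to leading order there. A duality argument then shows that raising $\|\nabla u\|_2$ to a fixed large power consumes a fixed amount of $\iint F$.

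## 2. Tools

We write $\|\cdot\|_r$ for the $L^r(\mathbb R^2)$ norm, $[\cdot]_\vartheta$ for the Hölder seminorm, and $y^\perp=(-y_2,y_1)$. The $R_i$ are the Riesz transforms. The $\Delta_j$ are homogeneous Littlewood–Paley blocks, with kernels $K_j$. Besides standard estimates for the heat equation, we use the following facts for smooth divergence-free $u$ with bounded derivatives.

**(T1)** The propagator $S=S(t,t')$ of $L$ and its adjoint are contractions on $L^1$ and $L^\infty$. Both satisfy

$$\|Sf\|_\infty\le C(t-t')^{-1}\|f\|_1,\qquad [Sf]_\vartheta\le C(t-t')^{-\vartheta/2}\|f\|_\infty,$$

where $C$ and $\vartheta\in(0,1)$ depend only on $\|u\|_{L^\infty_tL^2}$. The first bound is Nash's [N]. The second follows from the Harnack inequality [SSSZ, Theorem 1.1], because the stream function lies in $\dot H^1\subset BMO$.

**(T2)** (Aronson [A].) Let $c$ be bounded. For $0<t-t'\le2$, the fundamental solution of $L-c$ satisfies

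$$\frac{e^{-C|x-y|^2/(t-t')}}{C(t-t')}\le G(x,t;y,t')\le\frac{Ce^{-|x-y|^2/(C(t-t'))}}{t-t'},$$

where $C$ depends only on $\|u\|_{L^\infty_tL^4}$ and $\|c\|_{L^\infty_t(L^2+L^\infty)}$.

**(T3)** (Wente's inequality; see [CLMS].) The Euler pressure $p=R_iR_j(u_iu_j)$ solves $\Delta p=2\det A$, and $\|\nabla p\|_2\le C\|A\|_2^2$.

## 3. Identities for smooth solutions

In Sections 3–6, $(u,\Sigma)$ solves the fluid equation in (1.1) together with (1.3). The data lie in every $H^n$ and satisfy $\Sigma_0\in L^1$, $\sigma_0\ge0$, $\rho_0\ge0$, $\rho_0\not\equiv0$. The usual energy method gives a smooth local solution with

$$\frac d{dt}\|(u,\Sigma)\|_{H^n}^2\le C_n\big(1+\|A\|_\infty+\|u\|_\infty^2+\|\Sigma\|_\infty^2\big)\|(u,\Sigma)\|_{H^n}^2 .\tag{3.1}$$

Here one bounds $A\sigma$ and $u\cdot\nabla\Sigma$ in $H^{n-1}$ by Moser's inequality, and absorbs $\operatorname{div}\sigma$ into the stress diffusion.

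The Feynman–Kac formula writes $\sigma$ as a positive superposition of matrices $\Phi\sigma_0\Phi^T$ and $\rho\,\Phi\Phi^T$ with $\Phi$ invertible. Since $\rho>0$ for $t>0$, $\sigma$ is positive definite for $t>0$.

Fix $T$, and consider only times $t\le T$ within the lifespan. Constants $C$ depend only on $T,k,\bar\nu$ and upper bounds for $\|u_0\|_{H^1}$ and $\|\Sigma_0\|_{L^1\cap L^2}$.

### Energy and enstrophy

Put $s=\operatorname{tr}\sigma$ and $V=\operatorname{div}\sigma$. We have $\frac d{dt}(\|u\|_2^2+\int s)\le2k\int\rho_0$, so

$$\|u\|_2+\|\Sigma\|_1\le C.\tag{3.2}$$

Ladyzhenskaya's inequality gives

$$\frac d{dt}\|\Sigma\|_2^2+\|\nabla\Sigma\|_2^2\le C(k+\|A\|_2^2)\|\Sigma\|_2^2.\tag{3.3}$$

Using a cross term as in [CWZZ], set

$$H=\tfrac12\|A\|_2^2-\int\sigma:A=\tfrac12\|A\|_2^2+\int V\cdot u .$$

With $\mathbb P$ the Leray projection,
$$(\partial_t+u\cdot\nabla)A=-A^2-\nabla^2p+\nabla\mathbb PV-\nu(-\Delta)^\beta A.$$
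In two dimensions $\int(u\cdot\nabla u)\cdot\Delta u=0$. When we differentiate $H$, the two terms $\int\Delta\sigma:A$ cancel, and so do $(\sigma A^T):A$ and $\sigma:A^2$. This leaves

$$H'+\int\operatorname{tr}(A\sigma A^T)+\nu\|u\|_{\dot H^{1+\beta}}^2=-\int V\cdot\nabla p+\|\mathbb PV\|_2^2-\int V\cdot\big(ku+\nu(-\Delta)^\beta u\big).$$

Since $\sigma\ge0$ and $|\xi|^{4\beta}\le1+|\xi|^{2+2\beta}$, it follows that

$$H'\le-\int V\cdot\nabla p+C\|V\|_2^2+C.\tag{3.4}$$

For large $C_0$, the quantity $Y=1+H+C_0\|\Sigma\|_2^2$ is comparable to $1+\|A\|_2^2+\|\Sigma\|_2^2$. By (3.3), (3.4) and (T3), $Y'\le CY^2$. Hence there are constants $t_0>0$ and $N_0$ such that

$$\|A(t)\|_2\le N_0\quad(t\le t_0),\qquad N_0\ge3,\quad N_0^2\ge k,\quad N_0^2t_0\ge4.\tag{3.5}$$

### The determinant and the corrected force

Define

$$\zeta=\sigma_{11}-\sigma_{22}+2i\sigma_{12},\qquad z=\zeta/s,\qquad \phi=\log s,\qquad v=(\phi,z),$$

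$$D=\sqrt{s^2-|\zeta|^2},\qquad \lambda=D^2/s=s(1-|z|^2),\qquad \mathcal E=s|\nabla z|,\qquad \ell=2k\rho/s,$$

$$\omega=\partial_1u_2-\partial_2u_1,\qquad \gamma=\partial_1u_1-\partial_2u_2+i(\partial_1u_2+\partial_2u_1),\qquad \alpha=\operatorname{Re}(\gamma\bar z).$$

Note that $|z|<1$. The first equation in (1.3) becomes

$$Ls=(\alpha+\ell-k)s,\qquad L\zeta=i\omega\zeta+\gamma s-k\zeta.\tag{3.6}$$

With $\tilde L=L-2\nabla\phi\cdot\nabla$, this gives, for any function $y$,

$$L(sy)=s\tilde Ly+(\alpha+\ell-k)sy,\qquad \tilde Lz=i\omega z+\gamma-(\alpha+\ell)z.\tag{3.7}$$

Finally, define the corrected force

$$W=V-J^\perp,\qquad J=\tfrac12s\operatorname{Im}(\bar z\nabla z).$$

Then $|J|\le\mathcal E\le C|\nabla\sigma|$.

**Lemma 1.** *For $t>0$ the following hold.*

*(i) $F:=LD+kD$ satisfies $F\ge0$, $\mathcal E^2\le DF$ and $\iint F\le C$.*

*(ii) $\ell\le k+1/t$, $\ L\lambda\ge-(|\gamma|+k)\lambda$, and $|\nabla\lambda|\le|\nabla D|+\mathcal E$.*

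*(iii) $\|V\|_2^2\le\int V\cdot\nabla s+\frac14\int DF$.*

*(iv) $LW-AW=\frac12\lambda\nabla^\perp\omega+k(\nabla\rho-V)+\mathcal Q$, where $|\mathcal Q|\le C\mathcal E\,(|A|+|\nabla^2v|+k+\ell)$.*

*Proof.* (i) Computing $L(D^2)$ from (3.6) gives

$$DF=2k\rho s+|\nabla D|^2+|\nabla\zeta|^2-|\nabla s|^2.\tag{3.8}$$

We have $(\zeta,D)=s\,n$ with the unit vector $n=(z,\sqrt{1-|z|^2})$. So the last three terms add up to $s^2|\nabla n|^2\ge\mathcal E^2$. Now integrate $LD+kD=F$ against expanding spatial cutoffs, and use $D\le s$ and (3.2).

(ii) By (3.8), $F\ge2k\rho$. The maximum principle gives $s\ge D\ge2(1-e^{-kt})\rho$, which is the bound on $\ell$. By (3.7),
$$\tilde L(1-|z|^2)=2|\nabla z|^2-2\alpha(1-|z|^2)+2\ell|z|^2,$$
so $L\lambda\ge-(\alpha+k)\lambda$. For the last claim, differentiate $\lambda=D\sqrt{1-|z|^2}$.

(iii) Identify vectors with complex numbers. Then $2V=(\partial_1+i\partial_2)s+(\partial_1-i\partial_2)\zeta$. Hence

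$$\int V\cdot(V-\nabla s)=\frac14\int\big(|\nabla\zeta|^2-|\nabla s|^2\big),$$

and (3.8) applies.

(iv) The divergence of (1.3) is

$$LV-AV=\sigma_{ij}\partial_i\partial_ju+k(\nabla\rho-V).$$

Write $u=\nabla^\perp\psi$, so that $\omega=\Delta\psi$ and $\gamma=-2\psi_{12}+i(\psi_{11}-\psi_{22})$. Then

$$\sigma_{ij}\partial_i\partial_ju=\tfrac12\big(s\nabla^\perp\omega+\operatorname{Im}(\bar\zeta\,\nabla^\perp\gamma)\big).\tag{3.9}$$

Let $y=\frac12\operatorname{Im}(\bar z\nabla z)$ and $f=\tilde Lz$. The product rule gives

$$\tilde Ly=\tfrac12\operatorname{Im}(\bar f\nabla z+\bar z\nabla f)-A^Ty+2(\nabla^2\phi)y-\operatorname{Im}(\partial_i\bar z\,\nabla\partial_iz).$$

In $\operatorname{Im}(\bar z\nabla f)$, the term $|z|^2\nabla(\alpha+\ell)$ drops out because it is real. By (3.7),

$$LJ=\tfrac12\big(s|z|^2\nabla\omega+\operatorname{Im}(\bar\zeta\,\nabla\gamma)\big)+O\big(\mathcal E(|A|+|\nabla^2v|+k+\ell)\big).$$

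Rotate this identity and subtract it from the equation for $V$. By (3.9), the terms with $\nabla\gamma$ cancel. Since $|AJ^\perp|\le\mathcal E|A|$, (iv) follows. ∎

## 4. Rescaling and the logarithmic bound for $D$

For $N>N_0$, let $T_N$ be the first time at which $\|A\|_2=N$, if there is one. By (3.5), $T_N>t_0$. The *level-$N$ variables* are

$$N^{-1}u(x/N,t/N^2),\qquad N^{-2}\Sigma(x/N,t/N^2),\qquad 0\le t\le b:=N^2T_N\le TN^2 .$$

They satisfy (1.3) with $k$ replaced by $k/N^2$, so (3.3) and Lemma 1 remain valid. In these variables

$$\|u\|_{H^1}+\|\Sigma\|_1\le C,\qquad k\le1,\qquad \ell\le2\ \text{ for }t\ge1,$$

and the last term of (3.4) becomes $CN^{-4}$. The time integrals of $\|D\|_\infty$, $\|\nabla D\|_2$ and $\|F\|_1$ are invariant under this rescaling.

**Lemma 2.** *In level-$N$ variables, for $1\le t,t'\le b$,*

$$\|\Sigma(t)\|_{H^{3/2}}+\|\nabla\Sigma(t)\|_1\le C,\qquad \|\nabla\Sigma(t)-\nabla\Sigma(t')\|_2\le C|t-t'|^{1/4}.$$

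*Proof.* Nash's inequality and (3.3) give $\|\Sigma\|_2\le C$ for $t\ge1/4$. The function $f=(\partial_t-\Delta)\Sigma$ satisfies

$$\|f\|_1+\|f\|_2\le C(1+\|\Sigma\|_{H^{3/2}}).\tag{4.1}$$

For $t\le1$ we have $\|e^{t\Delta}\|_{L^2\to H^{3/2}}\le Ct^{-3/4}$. Duhamel's formula and the singular Gronwall lemma, on intervals of length $1/4$, bound $\|\Sigma\|_{H^{3/2}}$ for $t\ge1/2$. Duhamel's formula in $L^1$ then bounds $\|\nabla\Sigma\|_1$. Finally, $\partial_t\Sigma$ is bounded in $H^{-1/2}$, and interpolation with $H^{3/2}$ gives the last estimate. ∎

**Lemma 3.** *Let $N_0<N_1<N_2$, $I=[T_{N_1},T_{N_2}]$ and $\mathcal D=\int_I\|F\|_1dt$. In the original variables,*

$$\int_I\big(1+\|D\|_\infty+\|\nabla D\|_2\big)\,dt\le C(\log N_1+\mathcal D\log N_2).$$

*Proof.* We have $H^{3/2}\subset C^{1/2}$ and $[D]_{1/4}^2\le[D^2]_{1/2}$. Lemma 2 therefore gives $\|D(T_{N_1})\|_\infty\le CN_1^2$, and on $I$ it gives

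$$\|D\|_\infty\le CN_2^2,\qquad [D]_{1/4}\le CN_2^{9/4}.$$

So $D$ differs by at most $C$ from its average over a ball of radius $N_2^{-9}$. Applying Duhamel's formula and (T1) to this average,

$$\|D(t)\|_\infty\le C+C\min\Big(N_1^2,\frac1{t-T_{N_1}}\Big)+C\int_{T_{N_1}}^t\min\Big(N_2^{18},\frac1{t-t'}\Big)\|F(t')\|_1\,dt'.$$

Integration in $t$ gives the bound for $\|D\|_\infty$.

Next, $\Phi(D)=(1+D)\log(1+D)-D\ge0$ satisfies

$$L\Phi(D)+\frac{|\nabla D|^2}{1+D}\le F\log(1+D).$$

Hence $\int_I\int|\nabla D|^2/(1+D)\le C(\log N_1+\mathcal D\log N_2)$. To finish, use $\|\nabla D\|_2\le1+\|D\|_\infty+\int|\nabla D|^2/(1+D)$. ∎

## 5. The dual problem

This section uses level-$N$ variables. Fix $0<\tau<1$ and put $b'=b-\tau$. Let $g$ be either $p$ or $s$. By (3.2), (T3) and Lemma 2, for $t\ge1$,

$$g=R_iR_jg_{ij},\qquad \|g_{ij}\|_1\le C,\qquad \|g\|_{H^1}\le C.\tag{5.1}$$

Let $h$ solve

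$$\partial_th+u\cdot\nabla h+\Delta h=-g\,\mathbf 1_{t<b'}\quad\text{on }[1,b],\qquad h(b)=0.$$

Constants that depend on $\tau$ are written $C_\tau$.

**Lemma 4.** *On $[1,b]$,*

$$\|\nabla h\|_\infty+\|\nabla^2h\|_2+\|\partial_th\|_2\le C,\qquad \|\nabla h\|_2^2\le C\log N.$$

*Proof. Step 1: $\|h\|_{BMO}\le C$.* Let $\psi$ solve $L\psi=0$ from a time $t_1<b'$. Take its datum to have mean zero, to be supported in a ball $B$, and to be bounded by $|B|^{-1}$. Then

$$\int h(t_1)\psi(t_1)=\int_{t_1}^{b'}\!\!\int g\psi .$$

By (5.1), it suffices to show $\int\|R_iR_j\psi\|_\infty dt\le C$. We use only (T1), which is scale invariant. So we may assume that $B$ is a unit ball and $t_1=0$.

By (T1), the adjoint propagator maps $L^1$ to $\dot C^\vartheta$ with norm at most $Ct^{-1-\vartheta/2}$. Since the datum has mean zero, $\|\psi(t)\|_\infty\le C\min(1,t^{-1-\vartheta/2})$. A second use of (T1) gives $[\psi(t)]_\vartheta\le C\min(t^{-\vartheta/2},t^{-1-\vartheta})$. Splitting the singular integral into near and far parts,

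$$\|R_iR_j\psi\|_\infty\le C\|\psi\|_1^{\vartheta/(2+\vartheta)}[\psi]_\vartheta^{2/(2+\vartheta)}\le C\min\big(t^{-\frac{\vartheta}{2+\vartheta}},\,t^{-\frac{2+2\vartheta}{2+\vartheta}}\big).$$

This is integrable on $(0,\infty)$.

*Step 2: each frequency.* Let $\bar h$ be the mean of $h$ on $B(x,2^{-j})$. Since $\operatorname{div}u=0$,

$$\Delta_j(u\cdot\nabla h)(x)=\int\nabla K_j(x-y)\cdot u(y)\,(h(y)-\bar h)\,dy .$$

By Cauchy–Schwarz and Step 1, this is at most $C2^{j/2}(|\nabla K_j|*|u|^2)^{1/2}(x)$. Thus $\|\Delta_j(u\cdot\nabla h)\|_2\le C2^j$. Also $\|\Delta_jg\|_2\le C2^j$ by (5.1). Duhamel's formula gives

$$c_j:=\sup_t\|\Delta_j\nabla h\|_2\le C\min(1,4^jb).\tag{5.2}$$

*Step 3: high frequencies.* The number $X=\sup_j2^{3j/2}c_j$ is finite by smoothness. From $c_j\le\min(C,2^{-3j/2}X)$ and Bernstein's inequality,

$$\|\nabla h\|_\infty+\|\nabla^2h\|_2\le CX^{2/3},\qquad\|\nabla h\|_4\le CX^{1/3}.$$

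Since $\dot W^{1,4/3}\subset\dot H^{1/2}$, Duhamel's formula gives

$$X\le C\sup_t\big(\|g\|_{\dot H^{1/2}}+\|A\|_2\|\nabla h\|_4+\|u\|_4\|\nabla^2h\|_2\big)\le C(1+X^{2/3}).$$

Hence $X\le C$. Together with the equation, this proves the first claim. By (5.2) and $b\le TN^2$, we also get $\sum c_j^2\le C\log N$. ∎

The next lemma controls the term with $\nabla^2v$ in Lemma 1(iv). The point is that $D$ is relatively small on any cylinder where $s$ varies by a large factor.

**Lemma 5.** *If $4\le a\le b'$, then*

$$\int_a^{b'}\!\!\int D|\nabla^2v|^2|\nabla h|^2\le C_\tau\log N\int_a^b\big(\|D\|_\infty+N^{-2}\big)\,dt.$$

*Proof.* Fix $x_*\in\mathbb R^2$ and $t_*\in[a,b']$. Put

$$Q_r=B(x_*,r)\times(t_*-r^2,t_*+r^2),\qquad \bar s(r)=\sup_{Q_r}s.$$

*Step 1: a three-point inequality.* By (3.6), $s$ solves $Ls=cs$ with $|c|\le|\gamma|+2$, so (T2) applies. Represent $s$ from the time $t_*-2r^2$, and write $G(\mathbf x;y)$ for the kernel. For $\mathbf x\in Q_r$,

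$$C^{-1}r^{-2}e^{-C_1|y-x_*|^2/r^2}\le G(\mathbf x;y)\le Cr^{-2}e^{-|y-x_*|^2/(C_1r^2)},$$

with a large constant $C_1$. Put $\Theta^2=2C_1^2$ and $\theta=\Theta^{-2}$, and restrict to $r\le R$, where $2\Theta^2R^2=\tau$. If $\mathbf x^+=(x_*,t)$ with $\Theta^2r^2\le t-t_*\le2\Theta^2r^2$, then

$$G(\mathbf x^+;y)\ge C^{-1}r^{-2}e^{-C_1|y-x_*|^2/(\Theta^2r^2)}.$$

Note that $\theta C_1+C_1\Theta^{-2}=1/C_1$. For $\mathbf x,\mathbf x'\in Q_r$ we therefore have $G(\mathbf x;\cdot)\le CG(\mathbf x';\cdot)^\theta G(\mathbf x^+;\cdot)^{1-\theta}$ and $G(\mathbf x;\cdot)\le CG(\mathbf x^+;\cdot)$. By Hölder's inequality,

$$s(\mathbf x)\le Cs(\mathbf x')^\theta s(\mathbf x^+)^{1-\theta},\qquad s(\mathbf x)\le Cs(\mathbf x^+).\tag{5.3}$$

*Step 2: smallness of $D$.* Choose $n$ with $(1-\theta)^n\le1/9$, and set

$$r_0=\Theta^{-n}R,\qquad \underline s=\inf_{Q_{r_0}}s,\qquad \kappa=\bar s(r_0)/\underline s .$$

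By (5.3), $\bar s(r)/\underline s\le C(\bar s(\Theta r)/\underline s)^{1-\theta}$ for $r_0\le r\le R$. Iterating gives $\kappa^9\le C\bar s(R)/\underline s$. Hence, for all $t\in[t_*+\tau/2,t_*+\tau]$,

$$\kappa^8\,\bar s(r_0)\le C\bar s(R)\le Cs(x_*,t).$$

For the same $t$ and for $|t'-t_*|<r_0^2$, Lemma 1(ii) and the lower bound in (T2) give

$$\int_{B(x_*,r_0)}\lambda(t')\le C_\tau\lambda(x_*,t).$$

Multiply the last two displays, use $D^2=s\lambda$, take square roots, and average in $t$. This yields

$$\|D\|_{L^\infty_tL^2_x(Q_{r_0})}\le C_\tau\kappa^{-4}D_*,\qquad D_*:=\int_{t_*+\tau/2}^{t_*+\tau}\|D\|_\infty\,dt.\tag{5.4}$$

*Step 3: derivatives of $v$.* We have $(\partial_t-\Delta)\sigma=-\partial_i(u_i\sigma)+O((1+|A|)s)$. Here $u$ is bounded in $L^\infty_tL^{16}$ and $A$ is bounded in $L^\infty_tL^2$. Multiply by a cutoff supported in $Q_{r_0}$. Use maximal $L^{16}$ regularity for the divergence terms, and $\|\nabla e^{t\Delta}\|_{L^2\to L^{16}}\le Ct^{-15/16}$ for the others. This gives $\|\nabla\sigma\|_{L^{16}(Q_{r_0/2})}\le C_\tau\bar s(r_0)$, and so

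$$\|\nabla v\|_{L^{16}(Q_{r_0/2})}\le C_\tau\kappa .$$

By (3.6) and (3.7), $(\partial_t-\Delta)v=f_1+f_2$, where

$$f_1=(\alpha,\ i\omega z+\gamma-\alpha z),\qquad \|f_1\|_2\le C,\qquad |f_2|\le C(1+|u|^2+|\nabla v|^2).$$

Let $v_1$ solve $(\partial_t-\Delta)v_1=f_1$ on $\mathbb R^2$ with $v_1(t_*-1)=0$, and put $v_2=v-v_1$. This splitting does not depend on $x_*$. Since $\|\nabla v_1\|_8\le C$, the interior $L^8$ estimate for the heat equation, applied to $\nabla v_2$, gives

$$\|\nabla^2v_2\|_{L^8(Q_{r_0/4})}\le C_\tau\kappa^2.\tag{5.5}$$

*Step 4: the contribution of $v_2$.* We use Hölder's inequality, and the powers of $\kappa$ in (5.4) and (5.5) cancel:

$$\int_{Q_{r_0/4}}D|\nabla^2v_2|^2|\nabla h|^2\le C_\tau D_*\|\nabla h\|^2_{L^{8/3}_tL^8_x(Q_{r_0/4})}\le C_\tau D_*\int_{Q_{r_0}}\big(|\nabla h|^2+|\nabla^2h|^2+|\partial_th|^2\big).$$

The second inequality follows from the local energy estimate for $\nabla h$ and the embedding $L^\infty_tL^2\cap L^2_tH^1\subset L^{8/3}_tL^8$. Sum over $x_*\in\frac{r_0}4\mathbb Z^2$. By Lemma 4, the sum is at most $C_\tau D_*\log N$.

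*Step 5: the contribution of $v_1$.* Let $\varphi(t)=\|D(t)\|_\infty$ on $[a,b]\cap\{|t-t_*|<r_0^2\}$, and $\varphi=0$ elsewhere. By Lemma 2, $\varphi\le C$. Jensen's inequality gives

$$|\xi|^4|\hat v_1(t,\xi)|^2\le\int_{t_*-1}^t|\xi|^2e^{-|\xi|^2(t-t')}|\hat f_1(t',\xi)|^2dt'.$$

Let $\mathcal M$ be the Hardy–Littlewood maximal operator in time, and put $r=1+1/\log N$. Multiplying by $\varphi$ and integrating,

$$\int\varphi\,\|\nabla^2v_1\|_2^2\,dt\le C\int_{t_*-1}^{t_*+1}\mathcal M\varphi\le\frac C{r-1}\|\varphi\|_{L^r}\le C\log N\,\big(\|\varphi\|_{L^1}+N^{-2}\big).$$

The last step uses $y^{1/r}\le e^2y$ for $y\ge N^{-2}$. Since $\|\nabla h\|_\infty\le C$, this bounds the contribution of $v_1$.

Finally, sum Steps 4 and 5 over $t_*\in[a,b']\cap(a+\frac{r_0^2}{16}\mathbb Z)$. There are at most $C_\tau(b-a)$ terms. The intervals defining $D_*$ and $\varphi$ lie in $[a,b]$ and have overlap at most $C_\tau$. ∎

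## 6. The enstrophy bound

**Lemma 6.** *There are constants $\Lambda>1$ and $\eta>0$ with the following property. If $N>\Lambda N_0$ and $T_N$ exists, then*

$$\mathcal B:=\int_{T_{N/\Lambda}}^{T_N}\big(1+\|D\|_\infty+\|\nabla D\|_2+\log N\,\|F\|_1\big)\,dt\ge\eta .$$

*Proof.* Pass to level-$N$ variables. The interval becomes $[a,b]$ with $a\ge4$, and the term $1$ in $\mathcal B$ becomes $N^{-2}$. Lemma 2 at level $N/\Lambda$ gives

$$\|A(a)\|_2+\|\nabla\sigma(a)\|_1+\|V(a)\|_2\le C/\Lambda.\tag{6.1}$$

We claim that for $g=p$ and for $g=s$,

$$\Big|\int_a^b\!\!\int V\cdot\nabla g\Big|\le C\varepsilon_*,\qquad \varepsilon_*:=\tau+\Lambda^{-1}+C_\tau\mathcal B,\tag{6.2}$$

with $C$ independent of $\tau$ and $\Lambda$.

The times in $[b',b]$ contribute at most $C\tau$, so we may assume $a<b'$. The gradient of $h$ satisfies $(\partial_t+u\cdot\nabla+\Delta+A^T)\nabla h=-\nabla g$ for $t<b'$, and $h(b')=0$. Hence

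$$\int_a^{b'}\!\!\int V\cdot\nabla g=\int W(a)\cdot\nabla h(a)+\int_a^{b'}\!\!\int J^\perp\cdot\nabla g+\int_a^{b'}\!\!\int(LW-AW)\cdot\nabla h.\tag{6.3}$$

This is justified with spatial cutoffs, since $|W|\le C|\nabla\sigma|$ and the estimates below show that $\mathcal Q\cdot\nabla h$ is integrable.

The first term on the right is at most $C/\Lambda$, by (6.1) and Lemma 4. In the last term, insert Lemma 1(iv) and use

$$\int\lambda\nabla^\perp\omega\cdot\nabla h=-\int\omega\,\nabla^\perp\lambda\cdot\nabla h .$$

The rescaled $k$ is at most $CN^{-2}$. By Lemma 2, the term $k(\nabla\rho-V)$ therefore contributes at most $CN^{-2}(b-a)\le C\mathcal B$.

Next, $\|\mathcal E\|_2^2\le\|D\|_\infty\|F\|_1$. By Lemma 1(ii) and Lemma 4,

$$\iint\Big(|J||\nabla g|+\big(|\omega||\nabla\lambda|+\mathcal E(|A|+3)\big)|\nabla h|\Big)\le C\int_a^b\big(\|\nabla D\|_2+\sqrt{\log N}\,\|\mathcal E\|_2\big)dt\le C\mathcal B.$$

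Finally, by Lemma 5,

$$\int_a^{b'}\!\!\int\mathcal E|\nabla^2v||\nabla h|\le\Big(\int_a^b\|F\|_1\Big)^{1/2}\Big(\int_a^{b'}\!\!\int D|\nabla^2v|^2|\nabla h|^2\Big)^{1/2}\le C_\tau\mathcal B.$$

This proves (6.2).

Take $g=s$. Since $D\le C$, Lemma 1(iii) gives $\int_a^b\|V\|_2^2\,dt\le C\varepsilon_*$. Now take $g=p$. Then (3.4) and (6.1) give $H(b)\le C\varepsilon_*$. As $\|A(b)\|_2=1$,

$$\tfrac12\le C\varepsilon_*+C\|V(b)\|_2 .$$

Let $0<\delta<1$. If $b-a\ge\delta$, some $t\in[b-\delta,b]$ satisfies $\|V(t)\|_2^2\le C\varepsilon_*/\delta$. Otherwise take $t=a$ and use (6.1). In both cases the time continuity in Lemma 2 yields

$$\tfrac12\le C\big(\varepsilon_*+\delta^{1/4}+(\varepsilon_*/\delta)^{1/2}\big).$$

Fixing $\delta$ small gives $\varepsilon_*\ge c>0$, with $c$ independent of $\tau$ and $\Lambda$. Choose $\tau$ and $\Lambda$ with $\tau+\Lambda^{-1}\le c/2$. Then $\mathcal B\ge c/(2C_\tau)$. ∎

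**Proposition 7.** *$\|A(t)\|_2\le C$ for all $t\le T$ within the lifespan.*

*Proof.* Let $n$ and $K\geq2$ be integers with $\Lambda^n>N_0$, and suppose that the level $\Lambda^{Kn}$ is reached. Let $\mathcal D$ be the integral of $F$ between the hitting times of $\Lambda^n$ and $\Lambda^{Kn}$. Sum Lemma 6 over the $(K-1)n$ intermediate intervals and apply Lemma 3:

$$(K-1)\,n\,\eta\le C_2\,(n+Kn\mathcal D).$$

Here $C_2$ is independent of $n$ and $K$. Fix $K$ large. Then $\mathcal D\ge\eta/(2C_2)$.

Thus each passage from level $\Lambda^{K^in}$ to level $\Lambda^{K^{i+1}n}$ uses at least $\eta/(2C_2)$ of $\iint F$. By Lemma 1(i), the number of such passages is bounded. ∎

## 7. The kinetic equation

In this section $q\ge1$ is arbitrary, and $\mathcal Y$ is the space of divergence-free fields in $L^4(0,T;H^1)$.

We first record a uniqueness fact. For $u\in\mathcal Y$ and a matrix $c$ with $|c|\le C(1+|\nabla u|)$,

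$$\text{the Cauchy problem for } Ly=cy\text{ has at most one solution in }L^\infty_tL^2.\tag{7.1}$$

Indeed, for zero data, Duhamel's formula gives
$$\|y(t)\|_2\le C\int_0^t(t-t')^{-5/8}(1+\|u\|_{H^1})\|y\|_2\,dt',$$
and $t^{-5/8}\in L^{4/3}(0,T)$.

**Lemma 8.** *For $u\in\mathcal Y$, equation (1.2) has exactly one narrowly continuous solution $\mu\ge0$ with $M[\mu]\in L^\infty_t(L^1\cap L^2)$. Its stress satisfies*

$$\|\sigma[u]\|_{L^\infty_tL^2}\le C\|M_0\|_2,\qquad\|\sigma[u]-\sigma[\tilde u]\|_{L^\infty_tL^2}\le C\|M_0\|_2\|u-\tilde u\|_{\mathcal Y}.$$

*Here $C$ depends only on $q,\epsilon$ and upper bounds for $T$, $\|u\|_{\mathcal Y}$, $\|\tilde u\|_{\mathcal Y}$. For $q=1$ the moments solve (1.3).*

*Proof.* Let $B,B'$ be independent planar Brownian motions. For $(x_0,m_0)\in\mathbb R^4$ put $X_t=x_0+\sqrt2B_t$, and define

$$dm=\big(\nabla u(X_t,t)\,m-\epsilon\nabla U(m)\big)dt+\sqrt{2\epsilon}\,dB',$$

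$$Z_t=\exp\Big(\frac1{\sqrt2}\int_0^tu(X)\cdot dB-\frac14\int_0^t|u(X)|^2\Big).$$

For $f$ in $L^4_tL^2$ or in $L^2_tL^4$, the heat kernel bounds give

$$\mathbb E\Big[\int_{t'}^t|f(X)|\ \Big|\ X_{t'}\Big]\le C(t-t')^{1/4}\|f\|.$$

By Khasminskii's lemma, $\int_0^T|f(X)|$ has all exponential moments, and its $L^r(\mathrm{Prob})$ norm is at most $C_r\|f\|$. Apply this to $|\nabla u|$ and $|u|^2$, and to the same quantities for $\tilde u$ and $u-\tilde u$.

Since $m\cdot\nabla U\ge0$, Itô's formula and the Burkholder inequality bound $\sup_t|m_t|$ in every $L^r$ by $C_r(1+|m_0|)$. Since $\nabla U$ is monotone,

$$|m_t-\tilde m_t|\le e^{\int_0^T|\nabla u(X)|}\,\sup|\tilde m|\int_0^T|\nabla(u-\tilde u)(X)|.$$

The weight $Z$ has all moments. From $|Z-\tilde Z|\le(Z+\tilde Z)|\log Z-\log\tilde Z|$ we get $\|Z-\tilde Z\|_{L^r}\le C_r\|u-\tilde u\|_{\mathcal Y}$. With $w=1+U$ and $\Psi=m\otimes\nabla U$, it follows that

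$$\|Z_tw(m_t)\|_{L^2}\le Cw(m_0),\qquad\|Z_t\Psi(m_t)-\tilde Z_t\Psi(\tilde m_t)\|_{L^2}\le Cw(m_0)\|u-\tilde u\|_{\mathcal Y}.$$

Define $\int\varphi\,d\mu_t=\int\mathbb E[Z_t\varphi(X_t,m_t)]\,d\mu_0$. By Girsanov's theorem and Itô's formula, $\mu$ solves (1.2), and for $q=1$ its moments solve (1.3). For $\varphi=\varphi(x)$, Cauchy–Schwarz gives

$$\Big|\int\varphi\,M[\mu_t]\Big|\le C\int M_0\,(e^{t\Delta}\varphi^2)^{1/2}\le C\min\big(\|M_0\|_2\|\varphi\|_2,\ \|M_0\|_1\|\varphi\|_\infty\big).$$

This bounds $M[\mu]$ and $\sigma$. The same computation gives the Lipschitz bound.

For uniqueness, take any solution in the stated class. The drift is integrable against it, so its mass is constant. The superposition principle [Tr] says that a narrowly continuous probability solution with integrable coefficients is the flow of marginals of a weak solution of the associated SDE. After normalising the mass, apply it to $\mu$.

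Since $\rho\in L^\infty_tL^2$, we have $\int_0^T(|u|^2+|\nabla u|)(X)<\infty$ almost surely. For an equation with additive noise, weak solutions whose drift is almost surely square integrable have the same law [KS, Proposition 5.3.10]. This determines the law of $(m_0,X,B')$, which in turn determine $m$ pathwise. ∎

## 8. Proof of Theorem 1

We first complete the estimates for the smooth solutions of Section 3. The bounds in (a) follow from (3.2), (3.3) and Proposition 7.

**The bounds in (b).** Now (4.1) holds in the original variables. Duhamel's formula and the singular Gronwall lemma give $\|\Sigma(t)\|_{H^{1+\delta}}\le C_\delta t^{-\delta/2}$ for $0\le\delta<1$, where $C_\delta$ also depends on $\|\Sigma_0\|_{H^1}$. Therefore

$$\Sigma\ \text{ is bounded in }\ L^\infty_tH^1\cap L^2_tW^{1,r}\cap L^2_tL^\infty,\qquad 2\le r<\infty.\tag{8.1}$$

Following [ER], put $\mathcal R=(-\Delta)^{-1}\operatorname{curl}\operatorname{div}$ and $\Gamma=\omega+\mathcal R\sigma$. Then

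$$\partial_t\Gamma+u\cdot\nabla\Gamma+\nu(-\Delta)^\beta(\Gamma-\mathcal R\sigma)=f,\tag{8.2}$$

$$f=\mathcal R(A\sigma+\sigma A^T-k\sigma-u\cdot\nabla\sigma)+u\cdot\nabla\mathcal R\sigma .$$

By (8.1), $\|f\|_r\le\chi(t)(1+\|\Gamma\|_r)$ with $\chi$ bounded in $L^2(0,T)$. For even $r$ we also have

$$-\int\Gamma^{r-1}(-\Delta)^\beta(\Gamma-\mathcal R\sigma)\le C\|\Gamma\|_r^{r-2}\|\sigma\|_{W^{1,r}}^2 .$$

For $\beta=1$, this follows by integrating by parts and using Young's inequality. For $\beta<1$, write the left side as a double integral of increments $\delta_y$ against $|y|^{-2-2\beta}$. Then use

- $\delta_y(\Gamma^{r-1})=c\,\delta_y\Gamma$ with $0\le c\le(r-1)(\Gamma^{r-2}(x)+\Gamma^{r-2}(x+y))$;
- $-\delta_y\Gamma\,(\delta_y\Gamma-\delta_y\mathcal R\sigma)\le\frac14|\delta_y\mathcal R\sigma|^2$;
- $\|\delta_y\mathcal R\sigma\|_r\le C\min(1,|y|)\|\sigma\|_{W^{1,r}}$.

Testing (8.2) with $\Gamma^{r-1}$ and applying Gronwall's lemma now bounds $\|\Gamma\|_r$, hence $\|\nabla u\|_r$, uniformly in $\nu\le\bar\nu$.

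**The bounds in (c).** Let $\nu>0$. For even $r$, the Bernstein inequality of [CMZ] states

$$\int(\Delta_j\Gamma)^{r-1}(-\Delta)^\beta\Delta_j\Gamma\ge c\,4^{\beta j}\|\Delta_j\Gamma\|_r^r .$$

The kernel formula for the commutator gives $\|[\Delta_j,u\cdot\nabla]\Gamma\|_r\le C\|\nabla u\|_{2r}\|\Gamma\|_{2r}$. Applying $\Delta_j$ to (8.2) and integrating in time, we obtain for $j\ge0$

$$\|\Delta_j\omega\|_{L^1_tL^r}\le C_\nu4^{-\beta j}+C\|\Delta_j\sigma\|_{L^1_tL^r}\le C_\nu(4^{-\beta j}+2^{-j}).$$

Choose $r$ with $2/r<\min(2\beta,1)$, multiply by $2^{2j/r}$, and sum over $j$. This bounds $\nabla u$ in $L^1_tL^\infty$. By (3.1), smooth solutions are global, and $H^n$ bounds propagate.

**Existence.** Mollify $(u_0,\Sigma_0)$ with Gaussians. If $\nu=0$, also take viscosities $\nu_n\downarrow0$. The resulting global smooth solutions satisfy the relevant bounds above uniformly, and their time derivatives are bounded in $L^2_tH^{-1}$.

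By the Aubin–Lions lemma, a subsequence converges strongly in $L^2_{\rm loc}$, while $\nabla u^n$ converges weakly. This suffices to pass to the limit in every term. Let $(u,\Sigma)$ be the limit, and let $\mu$ be given by Lemma 8. By (7.1), the moments of $\mu$ equal $\Sigma$. So $(u,\mu)$ solves (1.1)–(1.2).

**Uniqueness.** Let $(u,\mu)$ be the solution in (c), and let $(\tilde u,\tilde\mu)$ be a solution in the class (a) with the same data. By Lemma 8, both satisfy (1.3). The differences $\delta u,\delta\Sigma$ lie in $L^2_tH^1$ and have time derivatives in $L^2_tH^{-1}$, so the $L^2$ energy identity holds.

After an integration by parts, the terms containing $\nabla\delta u\,\sigma$ or $\delta u\cdot\nabla\Sigma$ are bounded by $C\|\Sigma\|_{W^{1,4}}\|\delta u\|_2\|\delta\Sigma\|_{H^1}$. The other terms are bounded by a constant times

$$\|\nabla u\|_\infty\|\delta u\|_2^2+\|\nabla\delta\sigma\|_2\|\delta u\|_2+\|\nabla\tilde u\|_2\|\delta\sigma\|_4^2+\|\delta\Sigma\|_2^2.$$

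Absorbing $\nabla\delta\Sigma$, we find that $y=\|\delta u\|_2^2+\|\delta\Sigma\|_2^2$ satisfies

$$y'\le C\big(1+\|\nabla u\|_\infty+\|\Sigma\|_{W^{1,4}}^2\big)y .$$

Hence $\tilde u=u$, and then $\tilde\mu=\mu$ by Lemma 8. ∎

## 9. Proof of Theorem 2

**Local theory.** By Lemma 8, solutions correspond to fixed points in $\mathcal Y$ of

$$u\mapsto e^{\nu t\Delta}u_0+u_\sigma-\int_0^te^{\nu(t-t')\Delta}\mathbb P(u\cdot\nabla u)\,dt',\qquad u_\sigma=\int_0^te^{\nu(t-t')\Delta}\mathbb P\operatorname{div}\sigma[u]\,dt'.$$

Let $T\le1$. The first term has norm at most $C\|u_0\|_{H^{1/2}}$. Maximal regularity gives $\|u_\sigma\|_{\mathcal Y}\le CT^{1/4}\|\sigma\|_{L^\infty_tL^2}$. The bilinear term has norm at most $CT^{1/8}\|u\|_{\mathcal Y}^2$, because

$$\|u\cdot\nabla u\|_{8/5}\le C\|u\|_{H^1}^2,\qquad \|e^{\nu t\Delta}\|_{L^{8/5}\to H^1}\le Ct^{-5/8}.$$

By Lemma 8, the map is a contraction for a time depending only on $\|u_0\|_{H^{1/2}}$ and $\|M_0\|_2$. This gives local existence with $u\in C_tH^{1/2}$, and uniqueness. It remains to bound these two norms on finite time intervals.

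**Global bounds.** The drift of $w(m_t)$ is

$$\Psi(m):\nabla u-\epsilon|\nabla U|^2+\epsilon\Delta U\le\Psi(m):\nabla u+Cw .$$

Therefore $\int M(t)\le\int M_0+\int_0^t\int(\sigma:\nabla u+CM)$. Adding the energy equality for $u$ cancels the stress term. This bounds $M$ in $L^\infty_tL^1$ and $u$ in $L^\infty_tL^2\cap L^2_tH^1$.

The same drift bound gives

$$\mathbb E[w(m_t)\mid X]\le w(m_0)\exp\Big(C\int_0^t(1+|\nabla u(X)|)\Big).$$

Hence $M\le\bar M$, where $\bar M$ is the Feynman–Kac solution of $L\bar M=C(1+|\nabla u|)\bar M$ with datum $M_0$. As in Lemma 8, $\bar M\in L^\infty_tL^2$. By (7.1) it is the energy solution, so

$$\frac d{dt}\|\bar M\|_2^2\le C(1+\|\nabla u\|_2^2)\|\bar M\|_2^2 .$$

Thus $M$ and $\sigma$ are bounded in $L^\infty_tL^2$, and $u_\sigma$ is bounded in $L^\infty_tH^{1/2}$. Finally,

$$\frac d{dt}\|u-u_\sigma\|_{\dot H^{1/2}}^2\le C\|u\cdot\nabla u\|_{4/3}^2\le C\|\nabla u\|_2^2\,\|u\|_{\dot H^{1/2}}^2 .$$

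Gronwall's lemma bounds $\|u\|_{H^{1/2}}$, so the solution is global. ∎
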